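\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\ep}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\pd}{\partial}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\oM}{\overline{M}}
\newcommand{\tg}{\widetilde g}
\newcommand{\hg}{\widehat g}
\newcommand{\Bg}{\bar g}
\newcommand{\Bga}{\bar\gamma}
\newcommand{\Bn}{\bar\nabla}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
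\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\newcommand{\sm}{\mathsf m}
\newcommand{\sB}{\mathsf B}
\newcommand{\tri}[1]{{\vert\kern-0.25ex\vert\kern-0.25ex\vert #1\vert\kern-0.25ex\vert\kern-0.25ex\vert}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}
\renewcommand\leq\leqslant
\renewcommand\geq\geqslant

\begin{document}

\title[Einstein metrics without loss of derivatives]{Asymptotically anti-de Sitter Einstein metrics:\\ well-posedness without loss of derivatives}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the $(n+1)$-dimensional Lorentzian Einstein equations with prescribed timelike conformal infinity are locally well posed, for every $n\geq3$, in weighted Sobolev spaces of any integer order $s>\frac n2+1$. This is the classical threshold for the Cauchy problem without boundary. The solution is as regular as the initial data and depends continuously on them, and no polyhomogeneity is assumed. When the data are compatible to all orders we prove geometric uniqueness and the optimal regularity at infinity: the space-time has a smooth conformal compactification if $n$ is odd, and for even~$n$ this happens exactly when the obstruction tensor of the boundary metric vanishes. The proofs rest on a gauge in which the equations become a wave system with a diagonal, nonnegative inverse-square potential.
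\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper is concerned with the initial-boundary value problem for the equations
\begin{equation}\label{Einstein}
E(g):=\Ric(g)+ng=0
\end{equation}
for a Lorentzian metric $g$ on $I\times M$. Here $I=[-T_0,T_0]$ and $M$ is the interior of a compact manifold with boundary $\oM$ of dimension $n\geq3$, with boundary defining function~$x$. One prescribes the metric~$\tg$ and second fundamental form~$K$ of $\{t=0\}$, together with the metric~$\hg$ induced by $\Bg:=x^2g$ on $I\times\pd M$.

In arbitrary dimension, the reference result is the theorem of Enciso and Kamran~\cite[Theorem~1.1]{EK}. From polyhomogeneous data of class~$C^p$ it produces a polyhomogeneous solution of class~$C^q$, provided that $p\geq 2q+r_n$. More than half of the derivatives are thus lost, and data that are smooth up to the boundary are not shown to give a smooth conformal compactification. We shall remove both limitations.

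Some notation is needed to state the results. Let $(x,\theta)$ be product coordinates near $\pd M$. The letter $Z$ stands for a finite family of vector fields consisting of $\pd_t$ and of generators of the fields on~$\oM$ tangent to~$\pd M$. Near $\pd M$, each generator is taken to be either $x\pd_x$ or a field on~$\pd M$. We denote by $H^k_b$ the space of functions on~$M$ with $k$ spatial $Z$-derivatives in~$L^2$, for a measure that is smooth and positive on~$\oM$, and set $\cH^k:=\bigcap_{j\leq k}C^j_tH_b^{k-j}$. The space $\cO^k$ consists of the functions of class $C^k$ in $\{x>0\}$ whose $Z$-derivatives of order at most~$k$ are bounded, and $f=\cO(x^\be)$ means $f\in x^\be\cO^\infty$.

Tensors will be written in a smooth collar $(x,y^a)$ of $\RR\times\pd M$, where $y$ restricts to the identity on the boundary. One may think of $y=(t,\theta)$; other choices allow for initial surfaces that are not orthogonal to the boundary. Let
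\[
\ka:=\tfrac{n-1}2\,.
\]
On symmetric $2$-tensors we define, near the boundary, a weight $\sB$ and a matrix $\sm$ by
\begin{align*}
\sB(u_{ab},u_{xa},u_{xx})&:=(x^\ka u_{ab},\;x^\ka u_{xa},\;x^{\ka+1}u_{xx})\,,\\
\sm(u_{ab},u_{xa},u_{xx})&:=\ka\,\big((\ka+1)u_{ab},\;(\ka-1)u_{xa},\;(\ka-1)u_{xx}\big)\,,
\end{align*}
and we extend $\sB$ to a smooth automorphism in the interior. With a cutoff $\chi(x)$ equal to~$1$ near $x=0$, let $N:=\chi\,(\pd_x^2-\sm x^{-2})$ in the coordinates $(x,\theta)$. Our Sobolev spaces are $\bH^0:=L^2$, $\bH^1:=H^1_0$ and
\[
\bH^s:=\{u:\ \pd u,\ u/x\in H_b^{s-1},\ Nu\in H_b^{s-2}\}\quad (s\geq2),\qquad \cX^s:=\bigcap_{j\leq s}C^j_t\bH^{s-j}\,.
\]
Away from the boundary, $\bH^s$ is the usual space~$H^s$.

\begin{definition}\label{D.ref}
A metric $\ga$ on $I\times M$ is a {\em reference metric of order~$s$} for $\hg\in C^{s+1}$ if:
\begin{enumerate}
\item $\Bga:=x^2\ga$ is in $\cO^{s+1}$ and is Lorentzian on $I\times\oM$, with $dt$ and $\pd_t$ timelike.
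\item $\Bga-dx^2-\hg\in x^2\cO^{s+1}$ near the boundary.
\item $\sB^{-1}E(\ga)\in\cH^{s-1}$.
\end{enumerate}
\end{definition}

We look for solutions of the form
\begin{equation}\label{ansatz}
\Bg=\Bga+h\,,\qquad h=\sB u\,,
\end{equation}
in the gauge $W=0$ defined by~\eqref{W} below. Choose an initial lapse and shift for which $\pd_t$ is timelike. Then $(\tg,K)$, the gauge condition and the equations determine the formal time derivatives $u_j=\pd_t^ju|_{t=0}$. The data are {\em compatible to order~$s$} if
\begin{equation}\label{compat}
u_j\in\bH^{s-j}\qquad\text{for }0\leq j\leq s\,.
\end{equation}
This is obviously necessary for $u$ to be in~$\cX^s$. In Appendix~\ref{A.compat} we construct reference metrics for $\hg\in C^{s+n+1}$ and give a geometric criterion for~\eqref{compat}.

\begin{theorem}\label{T.main}
Let $n\geq3$, let $s>\frac n2+1$ be an integer and let $\ga$ be a reference metric of order~$s$ for~$\hg$. Assume that $(\tg,K)$ solve the constraint equations and are compatible to order~$s$. Then, for some $T>0$, there is an Einstein metric~\eqref{ansatz} on $[-T,T]\times M$ with $u\in\cX^s$, initial data $(\tg,K)$ and boundary metric~$\hg$. It is the only one with $W=0$ and the chosen initial lapse and shift. Moreover:
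\begin{enumerate}
\item Nearby compatible data have solutions on the same interval, and the map $(u_j)\mapsto u$ is continuous from $\prod_j\bH^{s-j}$ to~$\cX^s$.
\item If the hypotheses also hold for some $s'>s$, then $u\in\cX^{s'}$ on the same interval.
\item If $\ga$ is Einstein and $\sum_j\|u_j\|_{\bH^{s-j}}$ is small enough, one can take $T=T_0$.
\end{enumerate}
\end{theorem}

In particular, the hypotheses on the data are reproduced on every time slice, and item~(iii) gives the Cauchy stability of anti-de Sitter (AdS) space on any compact time interval, in every dimension and without symmetry.

For the smooth case, let $\cB^j$ be the space of functions whose ordinary derivatives of order at most~$j$ are in~$\cO^\infty$; equivalently, $\cB^j=C^\infty+x^j\cO^\infty$. A metric~$g$ is {\em regular} if $x^2g$ is in~$\cB^2$ and is nondegenerate up to the boundary. This covers the case where $x^2g$ is $C^2$ and polyhomogeneous, meaning that it has a full expansion in terms $x^i(\log x)^j$ with smooth coefficients.

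\begin{theorem}\label{T.smooth}
Suppose that the hypotheses of Theorem~\ref{T.main} hold for all~$s$. Then $g$ is regular and has the following properties:
\begin{enumerate}
\item Near $(-T,T)\times\pd M$ there are coordinates $(X,Y)$ of class $\cB^3$ in which $g=X^{-2}(dX^2+g_X)$, with $g_0=\hg$. If $n$ is odd, $g_X$ is smooth up to $X=0$. If $n$ is even, it is a smooth function of $(X,X^n\log X,Y)$, and it is smooth up to $X=0$ if and only if the obstruction tensor of~$\hg$ vanishes.
\item If $E(\ga)=\cO(x^{n-3/2})$ and $\Bga$ is smooth up to the boundary (respectively, polyhomogeneous), then so is $x^2g$ in the original coordinates.
\item Let $g'$ be any regular Einstein metric near $\{0\}\times\oM$ with initial data $(\tg,K)$ and boundary metric conformal to~$\hg$. Then $g=\Phi^*g'$ near $\{0\}\times\oM$, where the diffeomorphism $\Phi$ is $C^2$ up to the boundary and is the identity on $\{t=0\}$ and on $\{x=0\}$.
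\end{enumerate}
\end{theorem}

Item~(ii) has a version with finitely many derivatives (Proposition~\ref{P.expansion}), in which an expansion of class~$C^q$ only requires $s\geq q+3n$. We should also say what is not proved. At finite regularity, uniqueness is obtained only within the gauge, and our compatibility conditions are written in a different gauge from those of~\cite{EK}. The number of derivatives required of~$\hg$ is not claimed to be optimal.

For $n=3$, the existence and geometric uniqueness of solutions that are smooth up to the boundary is the fundamental theorem of Friedrich~\cite{Friedrich}. Later work based on conformally regular formulations includes a wave formulation~\cite{CV}, Robin boundary conditions~\cite{Souetre} and linear decay with dissipative conditions~\cite{Nutzi}, all in four dimensions. An extension of Friedrich's method to higher even space-time dimensions is suggested in~\cite{EK}, but we do not know of a place where it is carried out. Expansions at infinity go back to Fefferman and Graham~\cite{FG}. They were justified for Riemannian Einstein metrics in~\cite{CDLS} and, up to order~$n$, for given Lorentzian ones in~\cite{Shao}. Our function spaces are modeled on those used for the Klein--Gordon equation by Holzegel~\cite{Holzegel}, Vasy~\cite{Vasy} and Warnick~\cite{Warnick}. The role of the compatibility conditions in the AdS/CFT correspondence is discussed in~\cite{HW}.

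\section{Strategy of the proof}

As in~\cite{GL,EK}, the metric is written as an approximate solution, which carries the boundary datum, plus a decaying correction. The difference lies in the gauge, and none of the estimates of~\cite{EK} will be used.

The main difficulty is the following. In DeTurck's gauge, the components of~$h$ are coupled by terms $x^{-1}\pd_yh$. These are harmless in a formal expansion, but they scale like the wave operator and the energy does not control them. For linear fields on exact AdS space, Metsaev~\cite{Metsaev} found a modified de Donder gauge in which such terms are absent. It leads to Bessel operators of orders $\frac n2$, $\frac n2-1$ and $\frac n2-2$. The last order is not positive when $n=3,4$, so this gauge does not fit an $H^1_0$ theory in the two most important dimensions.

We use a nonlinear variant, which for flat $\Bga=dx^2+\hg$ reads
\[
\square_gy^a=0\,,\qquad \square_g\log x=-n\,.
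\]
The second equation was introduced by Fefferman and Graham~\cite{FGQ} in their study of $Q$-curvature. The Bessel orders are now $\frac n2$ and $\frac n2-1$. One singular coupling survives, namely $x^{-1}\pd_ah_{xx}$ in the equation for $h_{xa}$, but the extra power of~$x$ that $\sB$ assigns to $h_{xx}$ makes it regular. The proof then goes as follows.\smallskip

\noindent{\em Step 1: The modified equation.} In Section~\ref{S.modified} we show that $u$ solves a quasilinear wave system whose only critical term is the potential $\sm x^{-2}\geq0$.\smallskip

\noindent{\em Step 2: Solving the system.} Sections~\ref{S.Sobolev} and~\ref{S.linear} contain the product estimates and the linear theory. The latter follows the scheme of Kato~\cite{Kato} and Dafermos--Hrusa~\cite{DH} for regular mixed problems. In Section~\ref{S.iteration} the iteration closes at the exponent of Hughes, Kato and Marsden~\cite{HKM}.\smallskip

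\noindent{\em Step 3: Propagation of the gauge.} The form $W$ satisfies a system of the same kind, and therefore vanishes (Section~\ref{S.gauge}).\smallskip

\noindent{\em Step 4: Regularity and uniqueness.} Expansions at the boundary are obtained from ordinary differential equations in Section~\ref{S.regularity}. In Section~\ref{S.unique} we bring an arbitrary regular solution into our gauge.

\section{The modified Einstein equation}\label{S.modified}

Let $\nabla$ and $\Bn$ be the connections of $\Bga$ and $\Bg$, and let $C^\la_{\mu\nu}$ be the tensor $\Bn-\nabla$. We write $x_\mu:=\pd_\mu x$, $x^\mu:=\Bga^{\mu\nu}x_\nu$, $C^\la:=\Bg^{\mu\nu}C^\la_{\mu\nu}$ and $f:=|dx|^2_{\Bg}-|dx|^2_{\Bga}$. The gauge field and the modified Einstein operator are
\begin{align}
W^\la&:=C^\la+\frac{n-1}x(\Bg^{\la\mu}-\Bga^{\la\mu})x_\mu+\frac fx\,x^\la\,,\label{W}\\
Q_{\mu\nu}(g)&:=E_{\mu\nu}(g)-\Bn_{(\mu}W_{\nu)}+\frac{W^\la x_\la}x\,\Bg_{\mu\nu}\,,\label{Q}
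\end{align}
where the indices of $W$ and $C$ are lowered with~$\Bg$. As in any wave gauge, the condition $W|_{t=0}=0$ fixes $\pd_th_{t\mu}|_{t=0}$, and $Q(g)=0$ then determines the higher derivatives appearing in~\eqref{compat}.

We will use the notation
\[
Du:=(\pd u,u/x)\,,
\]
where $\pd u$ lists all the first order space-time derivatives, and we let $Z^{\leq j}u$ be the list of $Z$-derivatives of order at most~$j$. Points of $I\times\oM$ are denoted by~$z$. Let $\Omega\subset(I\times\oM)\times\RR^d$ be an open set with convex fibers that contains $\{w=0\}$. A function $A(z,w)$ is {\em admissible} if, for $|\al|\leq s-1$ and all~$\be$, the derivatives $Z^\al\pd_w^\be A$ are continuous in $\{x>0\}$ and bounded on compact subsets of~$\Omega$. For the Einstein equations, $\Omega$ is the set where $\Bg_{tt}<0$ and the spatial part $(\Bg_{ij})$ is positive definite.

We write $\equiv$ for equality modulo terms
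\[
x\,A(z,h)\,Dh+A'(z,h)(Dh,Dh)
\]
with admissible coefficients. Notice that $A(z,h)h\equiv0$.

\begin{lemma}\label{L.Q}
In the collar coordinates, set $\cL:=\Bg^{\al\be}\pd_\al\pd_\be-\frac{n-1}x\pd_x$. Near the boundary, the equation $Q(g)=0$ has the form
\begin{equation}\label{comps}
\begin{aligned}
\cL h_{ab}+\ell_{ab}&\equiv2E_{ab}(\ga)\,,\\
\Big(\cL+\frac{n-1}{x^2}\Big)h_{xa}-\frac1x\pd_ah_{xx}+\ell_{xa}&\equiv2E_{xa}(\ga)\,,\\
\Big(\cL-\frac2x\pd_x+\frac{2n}{x^2}\Big)h_{xx}+\ell_{xx}&\equiv2E_{xx}(\ga)\,.
\end{aligned}
\end{equation}
In each line, $\ell$ is a linear combination, with admissible coefficients, of $y$-derivatives of the components of~$h$ of the same type ($ab$, $xa$ or $xx$).
\end{lemma}

\begin{proof}
By Definition~\ref{D.ref}, $x^\mu-\delta^\mu_x\in x^2\cO^{s+1}$ and $\pd^2\Bga\in\cO^{s-1}$. Besides, the Christoffel symbols of~$\Bga$ with at least one index~$x$, and hence $\nabla^2x$, are in $x\cO^s$. The conformal transformation law of the Ricci tensor gives
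\begin{equation}\label{conf}
E(g)=\Ric(\Bg)+\frac{n-1}x\Bn^2x+\Big(\frac{\square_{\Bg}x}x-n\frac{|dx|^2_{\Bg}-1}{x^2}\Big)\Bg\,.
\end{equation}
Subtract the same identity for~$\ga$, and use that $\Bn_\mu\Bn_\nu x=\nabla_\mu\nabla_\nu x-C^\la_{\mu\nu}x_\la$. Up to $\equiv$, the three summands contribute
\[
-\tfrac12\Bg^{\al\be}\nabla_\al\nabla_\be h_{\mu\nu}+\Bn_{(\mu}C_{\nu)}\,,\qquad
\frac{n-1}x\,x^\rho\big(\tfrac12\nabla_\rho h_{\mu\nu}-\nabla_{(\mu}h_{\nu)\rho}\big)\,,
\]
and $-(x^{-1}C^\la x_\la+nx^{-2}f)\Bg_{\mu\nu}$. The third contribution is canceled by the last term of~\eqref{Q}, because $|dx|^2_{\Bga}-1\in x^2\cO^{s+1}$. Next, up to $x^{-1}$ times terms quadratic in~$h$,
\begin{equation}\label{Wlin}
W_\nu=C_\nu-\frac{n-1}xh_{\nu\rho}x^\rho-\frac1xh_{\al\be}x^\al x^\be x_\nu\,.
\end{equation}
Therefore
\[
-\Bn_{(\mu}W_{\nu)}\equiv-\Bn_{(\mu}C_{\nu)}+\frac{n-1}xx^\rho\nabla_{(\mu}h_{\nu)\rho}-\frac{n-1}{x^2}x_{(\mu}h_{\nu)x}+x_{(\mu}\pd_{\nu)}\frac{h_{xx}}x\,.
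\]
Adding up, we find that $2E_{\mu\nu}(\ga)-2Q_{\mu\nu}(g)$ is equivalent to
\[
\Bg^{\al\be}\nabla_\al\nabla_\be h_{\mu\nu}-\frac{n-1}x\pd_xh_{\mu\nu}+\frac{2(n-1)}{x^2}x_{(\mu}h_{\nu)x}-2x_{(\mu}\pd_{\nu)}\frac{h_{xx}}x\,.
\]
Expand now the covariant derivatives. A first order term is $\equiv0$ if it contains $\Bg^{xa}$ or a Christoffel symbol with an index~$x$. The remaining ones make up~$\ell$.
\end{proof}

\begin{proposition}\label{P.system}
With $h=\sB u$ and $F:=\sB^{-1}E(\ga)$, the equation $Q(g)=0$ is equivalent to a system
\begin{equation}\label{S}
\begin{gathered}
P_uu:=a^{\al\be}\pd_\al\pd_\be u-\sm x^{-2}u=G(u)\,,\\
G(u):=A_0F+A_1Du+x^{\ka-1}A_2(Du,Du)\,.
\end{gathered}
\end{equation}
Here $a$, $\pd_za$ and $A_i$ are admissible functions evaluated at $(z,x^\ka u)$. On~$\Omega$, the scalar coefficients $a^{\al\be}$ satisfy $a^{tt}<0$, their spatial part $(a^{ij})$ is positive definite, and $a^{xx}=1$ near the boundary.
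\end{proposition}

\begin{proof}
Only a neighborhood of the boundary needs attention. For any~$\sigma$,
\begin{equation}\label{conj}
x^{-\sigma}\Big(\pd_x^2-\frac{2\sigma}x\pd_x\Big)x^\sigma=\pd_x^2-\frac{\sigma(\sigma+1)}{x^2}\,.
\end{equation}
We divide the first two lines of~\eqref{comps} by $x^\ka$ and the third by $x^{\ka+1}$. The coefficients of $-x^{-2}u$ that result are
\[
\ka(\ka+1)\,,\qquad\ka(\ka+1)-(n-1)=\ka(\ka-1)\,,\qquad(\ka+1)(\ka+2)-2n=\ka(\ka-1)\,.
\]
The coupling term becomes $\pd_au_{xx}$, and the terms $\ell$ become admissible multiples of $\pd_yu$. Since $Dh$ is $x^\ka$ times a smooth linear function of~$Du$, a term $\equiv0$ divided by $x^{\ka+1}$ (or by $x^\ka$) has the form $A_1Du+x^{\ka-1}A_2(Du,Du)$. So do the terms produced by $\Bg^{x\be}-\delta^\be_x=x^2A+A'h$ when $\Bg^{\al\be}\pd_\al\pd_\be$ acts on the weights. Finally we divide by a positive function equal to $\Bg^{xx}$ near the boundary, which changes the potential by terms of the same form.
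\end{proof}

In~\eqref{S}, $\pd_\al\pd_\be$ may be read as the Hessian of a fixed product metric on $I\times\oM$, since another choice only changes~$A_1$. We may also assume that $u$ is $\RR^d$-valued and that $\sm$ is a constant diagonal matrix with entries $\ka(\ka\pm1)\geq0$. To see this, embed the bundle in a trivial one so that, near the boundary, the eigenbundles of~$\sm$ go to different blocks. If $\Pi$ is the orthogonal projection onto the image, impose~\eqref{S} on $\Pi u$ and add the equation $(1-\Pi)P_{\Pi u}(1-\Pi)u=0$ with zero data. The next three sections apply to any system of this form.

\section{Estimates in the adapted Sobolev spaces}\label{S.Sobolev}

Let $\|\cdot\|$ be the norm of $L^2(M)$. At each fixed time we set
\[
\|u\|_j:=\|Z^{\leq j}u\|\,,\qquad\tri u_r:=\|Du\|_{r-1}+\|Nu\|_{r-2}\,,
\]
omitting the last term if $r=1$. These norms include time derivatives. The commutators $[Z_i,Z_j]$ and $[Z_i,D]$ are smooth combinations of $Z$ and $D$, respectively, and
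\begin{equation}\label{NZ}
NZ_i=(Z_i+c_i)N+e_i\,DZ^{\leq1}
\end{equation}
with $c_i\in\{0,2\}$ and $e_i$ smooth. Hence $\sup_t\tri u_r$ is a norm on~$\cX^r$ and, for $r\geq2$, $u\in\cX^r$ if and only if $Z^{\leq r-2}u\in\cX^2$. If $\pd_x$ is taken in the collar coordinates, $N$ only changes by a smooth multiple of $DZ^{\leq1}$.

We will use Hardy's inequalities: for $\be>-\frac12$, the operators
\begin{equation}\label{Hardy}
\phi\mapsto x^{-\be-1}\int_0^xr^\be\phi(r)\,dr\,,\qquad\phi\mapsto x^\be\int_x^\infty r^{-\be-1}\phi(r)\,dr
\end{equation}
are bounded on $L^2(\RR^+)$. Recall also that $u\in H^1_0$ if and only if $\pd u$ and $u/x$ are in~$L^2$.

\begin{lemma}\label{L.Hardy}
Let $u\in\bH^2$ be a component on which $\sm=\sigma(\sigma-1)$. If $\sigma=1$ or $\sigma>\frac32$, the $L^2$ norms of $\pd_x^2u$ and $\pd_x(u/x)$ near the boundary are at most $C\|u\|_{\bH^2}$. If $\sigma>\frac32$, so are those of $u/x^2$ and $\pd_xu/x$.
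\end{lemma}

\begin{proof}
We can assume that $u$ is supported where $\chi=1$. The function $w:=(\pd_x-\sigma/x)u$ satisfies $(\pd_x+\sigma/x)w=Nu$. As $x^{-\sigma}\notin L^2$, we have $w=x^{-\sigma}\int_0^xr^\sigma Nu\,dr$, so $w/x$ and $\pd_xw$ are in~$L^2$. If $\sigma=1$, then $\pd_x(u/x)=w/x$ and $\pd_x^2u=Nu$. If $\sigma>\frac32$, apply~\eqref{Hardy} to $u/x^2=-x^{\sigma-2}\int_x^\infty r^{1-\sigma}(w/r)\,dr$; the other bounds follow.
\end{proof}

From now on $s>\frac n2+1$. We say that $b$ is a {\em multiplier}, with constant~$\Lambda$, if for all $j\leq s-1$ multiplication by~$b$ preserves $\cH^j$ and $\|bv\|_j\leq\Lambda\|v\|_j$ at each time. In particular, $|b|\leq\Lambda$.

\begin{lemma}\label{L.mult}
One has $\|f\|_{L^\infty}\leq C\|x^{-1/2}f\|_{s-1}$. If $|\be|+\sum_i|\al_i|\leq j\leq s-1$, then
\begin{equation}\label{prod}
\Big\|Z^\be v\prod_iZ^{\al_i}f_i\Big\|\leq C\|v\|_j\prod_i\|x^{-1/2}f_i\|_{s-1}\,.
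\end{equation}
Suppose that $u\in\cX^s$ and that the graph of $x^\ka u$ lies in a fixed compact subset of~$\Omega$. Then $A(z,x^\ka u)$ is a multiplier for every admissible~$A$, and so is $\pd[a(z,x^\ka u)]$. Their constants are controlled by $\|Du\|_{s-1}$, and they are Lipschitz functions of~$u$ on bounded sets for this norm.
\end{lemma}

\begin{proof}
The space $x^{1/2}H^k_b$ is the ordinary Sobolev space $H^k$ of $M$ with a cylindrical end $dx^2/x^2+d\theta^2$. For $k=s-1>\frac n2$ one has there the usual embedding $H^k\subset L^\infty$ and the product rule $H^{k-i}\cdot H^l\subset H^{l-i}$, $0\leq i\leq l\leq k$. Starting from $x^{1/2}Z^\be v$ and multiplying by one factor at a time gives~\eqref{prod}. The other claims follow by the chain rule, since $x^\ka u$ and $\pd(x^\ka u)$ are in $x^{1/2}\cH^{s-1}$.
\end{proof}

\begin{lemma}\label{L.quad}
At each time,
\begin{align}
\|x^{\ka-1}Du\|_{L^\infty}&\leq C\tri u_s\,,\label{q1}\\
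\|x^{\ka-1}(Z^{\leq1}Du)\,v\|&\leq C\tri u_s\|v\|_{H^1}\,,\label{q2}\\
\|x^{\ka-1}Du\otimes Du'\|_{s-1}&\leq C\tri u_s\tri{u'}_s\,.\label{q3}
\end{align}
\end{lemma}

\begin{proof}
For $n\geq4$ we have $\ka-1\geq\frac12$, and Lemma~\ref{L.mult} applies with $f=x^{\ka-1}Du$.

For $n=3$ we have $\ka=1$, $s\geq3$ and $\sigma\in\{1,2\}$. Lemma~\ref{L.Hardy} then gives $\|Z^{\leq s-2}Du\|_{H^1}\leq C\tri u_s$. As $\pd M$ is a surface, near the boundary
\[
Du\in L^2_xH^2_\theta\cap H^1_xH^1_\theta\subset L^\infty_xH^{3/2}_\theta\subset L^\infty\,,
\]
which proves~\eqref{q1}. The embedding $H^1\subset L^4$ yields~\eqref{q2}. Consider finally a product $Z^\al Du\,Z^\be Du'$ with $|\al|+|\be|\leq s-1$. Either one factor is undifferentiated, hence bounded, or both factors are in $H^1\subset L^4$.
\end{proof}

\section{Estimates for the linear equation}\label{S.linear}

Let $P:=a^{\al\be}\pd_\al\pd_\be-\sm x^{-2}$, where $a=a(z)$ is Lipschitz and satisfies $a^{tt}\leq-\delta$, $(a^{ij})\geq\delta$ and $|a|\leq1/\delta$. The constant $C_0$ will depend on~$a$ only through~$\delta$. We write the estimates for $t\geq0$.

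\begin{lemma}\label{L.energy}
For $F\in L^1_tL^2$ and Cauchy data in $H^1_0\times L^2$, the equation $Pu=F$ has a unique solution with $Du\in L^\infty_tL^2$. It belongs to~$\cX^1$ and
\[
\|Du(t)\|\leq C_0\|Du(0)\|+C\int_0^t\big(\|Du\|+\|F\|\big)\,.
\]
\end{lemma}

\begin{proof}
By Hardy's inequality, the potential is a bounded, nonnegative, time-independent form on~$H^1_0$, so the classical argument applies. The energy
\[
\int_M\big(-a^{tt}|\pd_tu|^2+a^{ij}\pd_iu\cdot\pd_ju+x^{-2}\,\sm u\cdot u+|u|^2\big)
\]
is equivalent to $\|Du\|^2$. Testing the equation against $\pd_tu$ gives the estimate when $\pd_tu\in L^2_tH^1_0$, and Galerkin's method gives existence.

Given any solution with $Du\in L^\infty_tL^2$, continue it to a larger time interval using the existence statement. Write the equation in divergence form and apply a mollifier $J_\ep$ in~$t$. The error is $\pd_\al r_\ep^\al$ with $r^\al_\ep:=[a^{\al\be},J_\ep]\pd_\be u$, and $r_\ep\to0$ in $H^1_tL^2$ by Friedrichs' lemma. After integrating by parts in space and time, its contribution to the energy identity tends to zero. Applying this identity to $J_\ep u-J_{\ep'}u$ and to $J_\ep u$ proves that $u\in\cX^1$ and that the estimate holds. Uniqueness follows.
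\end{proof}

In the rest of the section we assume that $a$ is $C^1$ in the interior, that $a$ and $\pd a$ are multipliers, and that $a^{xx}=1$ near the boundary. Then
\begin{equation}\label{PN}
P=N+b\,DZ^{\leq1}\,,
\end{equation}
where $b$ and $Zb$ are multipliers. By~\eqref{NZ}, $PZ_i=(Z_i+c_i)P+b_iDZ^{\leq1}$ with multipliers~$b_i$. Iterating this identity,
\begin{equation}\label{comm}
PZ^\al u=(Z+c)^\al Pu+\sum_{|\al'|+|\al''|=|\al|-1}(Z+c)^{\al'}\big(b_iDZ^{\leq1}Z^{\al''}u\big)
\end{equation}
in the sense of distributions in the interior. Consequently,
\begin{equation}\label{commest}
\|PZ^\al u\|\leq C\big(\|Pu\|_{|\al|}+\|Du\|_{|\al|}\big)\qquad\text{for }|\al|\leq s\,.
\end{equation}
For $u\in\cX^r$ with $2\leq r\leq s+1$, Lemma~\ref{L.energy} and~\eqref{PN} thus give
\begin{align}
\|Du(t)\|_{r-1}&\leq C_0\|Du(0)\|_{r-1}+C\int_0^t\big(\|Du\|_{r-1}+\|Pu\|_{r-1}\big)\,,\label{est1}\\
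\|Nu(t)\|_{r-2}&\leq C\|Du(t)\|_{r-1}+\|Pu(0)\|_{r-2}+C\int_0^t\|Pu\|_{r-1}\,.\label{est2}
\end{align}
To show that solutions do have this regularity we need two lemmas. Let us write $P=P'\pd_t+L$, with $P':=a^{tt}\pd_t+2a^{ti}\pd_i$.

\begin{lemma}\label{L.elliptic}
For large $\la$ and uniformly in~$t$, $L-\la$ is an isomorphism $H^1_0\to H^{-1}$ and $\bH^r\to H_b^{r-2}$, for $2\leq r\leq s$.
\end{lemma}

\begin{proof}
The first claim is the Lax--Milgram lemma. Suppose that $u\in H^1_0$ and $Lu\in L^2$. Then $\phi:=L_0u\in L^2$, where $L_0$ is the corresponding operator in divergence form. Let $\tau_\eta$ be the pullback by the flow of a spatial field~$Z_i$, which preserves~$H^1_0$. The operator $\tau_\eta L_0\tau_\eta^{-1}-L_0:H^1_0\to H^{-1}$ has norm $O(\eta)$, and $\|\tau_\eta\phi-\phi\|_{H^{-1}}=O(\eta)$. By coercivity, $\|\tau_\eta u-u\|_{H^1_0}=O(\eta)$. Thus $Z_iu\in H^1_0$, and $Nu\in L^2$ by~\eqref{PN}. This is the case $r=2$.

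If $u\in\bH^{r-1}$ and $Lu\in H^{r-2}_b$, the analog of~\eqref{commest} for~$L$ shows that $LZ^\al u\in L^2$ for spatial $Z^\al$ with $|\al|\leq r-2$. Hence $Z^\al u\in\bH^2$, and we conclude by induction.
\end{proof}

\begin{lemma}\label{L.ext}
Given $u_j\in\bH^{r-j}$ for $0\leq j\leq r-1$, there is $w\in\cX^r$, with norm bounded by those of the~$u_j$, such that $\pd_t^jw(0)=u_j$ for these~$j$.
\end{lemma}

\begin{proof}
The case $r=1$ is trivial, so let $r\geq2$. It suffices to define $w$ for small~$t$. Take $\varphi\in C_c^\infty(\RR^n)$ with integral~$1$ and vanishing moments of orders $1,\dots,r$. Using a partition of unity, and the coordinates $\zeta=(\log x,\theta)$ near the boundary, set $S_t\phi:=\int\varphi(\eta)\phi(\zeta+t\eta)\,d\eta$. Translations in these coordinates are strongly continuous on each~$\bH^l$.

For $j\leq r-2$, let $w_j:=t^jS_tu_j/j!$. A field $Z$ applied to~$w_j$ can be made either to fall on~$u_j$ or to use up a factor of~$t$, at the price of changing the kernel. Hence $Z^\al w_j$ involves at most $\max\{|\al|-j,0\}$ derivatives of~$u_j$, and $w_j\in\cX^r$.

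For $j=r-1$, let $\Theta:=(1-\Delta+\sm x^{-2})^{1/2}$, where $\Delta$ is the Dirichlet Laplacian of a metric on $\oM$ of product type near the boundary. The domain of $\Theta$ is $H^1_0$, and that of $\Theta^2$ is $\bH^2$ by Lemma~\ref{L.elliptic}. By the spectral theorem, $t\psi(t\Theta)u_j\in\cX^2$ for all $\psi\in C_c^\infty(\RR)$. Take $\psi=1$ near~$0$ and $w_j:=t^jS_t\psi(t\Theta)u_j/j!$. Using up $r-2$ factors of~$t$ as before, we find that $Z^{\leq r-2}w_j\in\cX^2$.

In both cases $w_j=t^ju_j/j!+o(t^{r-1})$ in~$L^2$, so we can take $w:=\sum_jw_j$.
\end{proof}

\begin{theorem}\label{T.linear}
Let $1\leq r\leq s$ and $F\in\cH^{r-1}$. Suppose that $u_j\in\bH^{r-j}$, $0\leq j\leq r$, satisfy the relations obtained by differentiating $Pu=F$ up to $r-2$ times in~$t$ at $t=0$. Then the solution with data $(u_0,u_1)$ is in~$\cX^r$, and $\pd_t^ju(0)=u_j$.
\end{theorem}

\begin{proof}
The case $r=1$ is Lemma~\ref{L.energy}. Assume the statement for $r-1$. We will construct $v=\pd_tu$ first. Let $\mathcal V$ be the set of $v\in\cX^{r-1}$ with $\pd_t^iv(0)=u_{i+1}$ for $i\leq r-2$, which is nonempty by Lemma~\ref{L.ext}. For $v\in\mathcal V$ define
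\[
\cE v:=(L-\la)^{-1}\Big(F-P'v-\la u_0-\la\int_0^tv\Big)\,.
\]
The bracket is in $\cH^{r-2}$. Denote by a dot the time derivative of the coefficients, so that $\dot L=\dot b\,DZ^{\leq1}$ involves only spatial derivatives. By Lemma~\ref{L.elliptic} and the formula for the derivative of an inverse, $\cE v\in\bigcap_{i\leq r-2}C^i_t\bH^{r-i}$. The relations among the~$u_j$ give $\pd_t^i\cE v(0)=u_i$ for $i\leq r-3$. Therefore the right-hand side of
\begin{equation}\label{eqv}
P\tilde v=\pd_tF-\dot P'v-\dot L\,\cE v\,,\qquad(\tilde v,\pd_t\tilde v)(0)=(u_1,u_2)\,,
\end{equation}
is in $\cH^{r-2}$, and $u_1,\dots,u_r$ satisfy the hypothesis of order $r-1$ for this problem. Thus $\tilde v\in\mathcal V$.

By~\eqref{est1}, the differences $d_l$ of consecutive iterates of the affine map $v\mapsto\tilde v$ satisfy
\[
\|Dd_{l+1}(t)\|_{r-2}\leq C\int_0^t\sup_{[0,t']}\|Dd_l\|_{r-2}\,dt'\,.
\]
Together with~\eqref{est2}, this shows that the iterates converge to a fixed point $v\in\mathcal V$. Let $u:=\cE v$. Then $u(0)=u_0$, since $\pd_tv(0)=u_2$. The bracket defining $\cE v$ is differentiable in~$t$ with values in $H^{-1}$, and~\eqref{eqv} yields
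\[
(L-\la)\pd_tu=\pd_tF-\dot P'v-P'\pd_tv-\la v-\dot Lu=(L-\la)v\,.
\]
Hence $\pd_tu=v$. It follows that $Pu=F$ and $u\in\cX^r$.
\end{proof}

\section{Convergence of the iteration}\label{S.iteration}

\begin{theorem}\label{T.system}
Consider a system~\eqref{S} with $F\in\cH^{s-1}$. Assume that the graph of $x^\ka u_0$ lies in~$\Omega$ and that the formal time derivatives satisfy~\eqref{compat}. Then there is a unique solution $u\in\cX^s$ on some interval $[-T,T]$. For a given system, $T$ is bounded below in terms of $\sum_j\|u_j\|_{\bH^{s-j}}$ and of a compact subset of~$\Omega$ containing that graph. Items~(i) and~(ii) of Theorem~\ref{T.main} hold, and so does~(iii) if $F=0$.
\end{theorem}

\begin{proof}
{\em Estimates for the nonlinearity.} Let $u,u',u''$ range over a bounded subset of~$\cX^s$, with the graphs of $x^\ka u$ and $x^\ka u'$ in a compact subset of~$\Omega$. Then
\begin{align}
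\|G(u)\|_{s-1}&\leq C\big(\|F\|_{s-1}+\tri u_s\big)\,,\label{G1}\\
\|G(u)-G(u')\|_{s-1}&\leq C\tri{u-u'}_s\,,\label{G2}\\
\|G(u)-G(u')\|+\|(P_u-P_{u'})u''\|&\leq C\|D(u-u')\|\,.\label{G3}
\end{align}
The first two bounds follow from Lemma~\ref{L.mult} and~\eqref{q3}. For the third, notice that the coefficients differ by at most $Cx^\ka|u-u'|\leq Cx^{\ka+1}|D(u-u')|$, while $x^{1/2}F$, $x^{1/2}Du$ and $x^{\ka-1}Du$ are bounded. By~\eqref{PN},
\[
|(P_u-P_{u'})u''|\leq Cx^\ka|u-u'|\,|Z^{\leq1}Du''|\,,
\]
which is estimated using~\eqref{q2}.\smallskip

\noindent{\em Boundedness in the high norm.} Let $\mathcal S$ be the set of $w\in\cX^s$ on $[-T,T]$ with
\[
\pd_t^jw(0)=u_j\quad(j\leq s-1)\,,\qquad\|Dw\|_{s-1}\leq R\,,\qquad\|Nw\|_{s-2}\leq R'\,.
\]
It is nonempty for large $R,R'$ by Lemma~\ref{L.ext}. Since $|x^\ka(w-u_0)|\leq CRT$, for small~$T$ the operators $P_w$ satisfy the assumptions of Section~\ref{S.linear}. Here $\delta$ is fixed by the data, and the multiplier constants depend on~$R$ but not on~$R'$.

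Consider the equation $P_wu=G(w)$. Its first $s-2$ time derivatives at $t=0$ involve $w$ only through $u_0,\dots,u_{s-1}$. Hence Theorem~\ref{T.linear} gives a solution $u\in\cX^s$ with $\pd_t^ju(0)=u_j$ for $j\leq s$. By \eqref{est1}, \eqref{est2} and~\eqref{G1},
\begin{align*}
\|Du\|_{s-1}&\leq e^{C(R)T}\big(C_1+TC(R,R')\big)\,,\\
\|Nu\|_{s-2}&\leq C(R)\|Du\|_{s-1}+C_1+TC(R,R')\,,
\end{align*}
where $C_1$ depends only on the data. Choosing first~$R$, then~$R'$ and finally~$T$, we obtain $u\in\mathcal S$.\smallskip

\noindent{\em Convergence in the low norm.} By~\eqref{G3} and Lemma~\ref{L.energy}, the map $w\mapsto u$ is a contraction for the norm of~$\cX^1$ if $T$ is small. The iterates converge to a solution~$u$ of~\eqref{S} with $\tri u_s\in L^\infty_t$, and the same estimate proves uniqueness. For $|\al|\leq s-1$ we have $P_uZ^\al u\in L^\infty_tL^2$ by~\eqref{commest}, so $Z^\al u\in\cX^1$ by Lemma~\ref{L.energy}. Then~\eqref{PN} gives $Nu\in\cH^{s-2}$, and $u\in\cX^s$.

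A solution satisfies~\eqref{compat} at every time. It can therefore be continued as long as $\tri u_s$ stays bounded and the graph of $x^\ka u$ stays in a compact subset of~$\Omega$. When $F=0$, the estimates \eqref{est1}, \eqref{est2} and~\eqref{G1} give $\tri{u(t)}_s\leq Ce^{C|t|}\tri{u(0)}_s$ while the left-hand side is small. This proves~(iii).\smallskip

\noindent{\em Persistence of regularity.} Suppose that the hypotheses hold for $s+1$. Applying one field~$Z$ to $G(u)$ and using Lemma~\ref{L.mult} and~\eqref{q3}, we get
\[
\|G(u)\|_s\leq C(\tri u_s)\,(1+\tri u_{s+1})\,.
\]
The constants in \eqref{est1}--\eqref{est2} with $r=s+1$ also depend only on $\tri u_s$. By Gr\"onwall's inequality $\tri u_{s+1}$ cannot blow up in $[-T,T]$, and (ii) follows by induction.\smallskip

\noindent{\em Continuous dependence.} It suffices to argue on a short interval and repeat the argument finitely many times. Let $u^l$ be solutions whose data converge to those of~$u$. They are bounded in~$\cX^s$ and converge to~$u$ in~$\cX^1$. The coefficients of $P_{u^l}$, being uniformly Lipschitz, then converge uniformly.

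Fix $|\al|\leq s-1$ and $\ep>0$. By~\eqref{comm}, \eqref{G2} and Lemma~\ref{L.mult},
\[
\|P_{u^l}Z^\al u^l-P_uZ^\al u\|\leq C\tri{u^l-u}_s\,.
\]
Approximating the data and source of $Z^\al u$ and using Theorem~\ref{T.linear}, choose $U\in\cX^2$ such that $U-Z^\al u$ and $P_u(U-Z^\al u)$ have norm less than~$\ep$ in $\cX^1$ and $L^1_tL^2$, respectively. By~\eqref{PN}, $(P_{u^l}-P_u)U\to0$ in $L^\infty_tL^2$. Lemma~\ref{L.energy}, applied to $Z^\al u^l-U$, now gives
\[
\|DZ^\al(u^l-u)(t)\|\leq C\ep+o(1)+C\int_0^t\tri{u^l-u}_s\,.
\]
The same bound holds for $\|N(u^l-u)\|_{s-2}$, by~\eqref{PN} and by~\eqref{G2} integrated in time. Gr\"onwall's inequality yields~(i).
\end{proof}

\section{Propagation of the gauge condition}\label{S.gauge}

Theorem~\ref{T.system} provides a solution of $Q(g)=0$ with the required data; the boundary metric is~$\hg$ because $|h|\leq Cx^2$ by~\eqref{q1}. Conversely, an Einstein metric with $W=0$ satisfies $Q(g)=0$. Theorem~\ref{T.main} is thus a consequence of the following result.

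\begin{proposition}
If the constraint equations hold, this solution has $W=0$.
\end{proposition}

\begin{proof}
In this proof indices are raised with~$\Bg$. In terms of~$\Bg$, the contracted Bianchi identity is
\[
\Bn^\mu E_{\mu\nu}-\tfrac12\pd_\nu E^\mu_\mu-\frac{n-1}xE_{\mu\nu}\Bn^\mu x=0\,.
\]
Insert $E_{\mu\nu}=\Bn_{(\mu}W_{\nu)}-x^{-1}W^\la x_\la\Bg_{\mu\nu}$. The two terms containing $x^{-1}\Bn^\mu x\,\Bn_\nu W_\mu$ cancel, and we are left with
\begin{multline}\label{eqW}
\square_{\Bg}W_\nu-\frac{n-1}x\Bn^\mu x\,\Bn_\mu W_\nu+\frac{n-1}{x^2}W^\la x_\la\,x_\nu\\
+\Big(\Ric(\Bg)_{\mu\nu}+\frac{n-1}x\Bn_\mu\Bn_\nu x\Big)W^\mu=0\,.
\end{multline}
Set $v:=x^{-\ka}W$. We have $\Bg^{x\be}-\delta^\be_x=O(x^2)$, $|\pd\Bg|\leq C$ and $|\pd^2\Bg|\leq C(1+x^{\ka-1}|Z^{\leq1}Du|)$. Hence \eqref{conj} and~\eqref{q2} turn~\eqref{eqW} into
\begin{equation}\label{eqW2}
\|\Bg^{\al\be}\pd_\al\pd_\be v-\sm x^{-2}v\|\leq C\|Dv\|\,,
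\end{equation}
where $\sm$ is now $\ka(\ka+1)$ on $v_a$ and $\ka(\ka-1)$ on~$v_x$.

We must check that $Dv\in L^\infty_tL^2$. Since $v$ is an admissible multiple of~$Du$, we have $v\in\cH^1$, so only $\pd_xv$ and $v/x$ are in question. By~\eqref{Wlin},
\[
W_a=\Big(\pd_x-\frac{n-1}x\Big)h_{xa}+\cdots,\qquad W_x=\Big(\frac12\pd_x-\frac nx\Big)h_{xx}-\frac12\hg^{ab}\pd_xh_{ab}+\cdots,
\]
where the dots are Lipschitz multiples of $Z^{\leq1}h$ and of $h\,Dh$. We claim that the $x$-derivative of each term is in $x^\ka L^2$, uniformly in time. For the dots this holds because $Z^{\leq1}Dh\in x^\ka L^2$ and $Dh$ is bounded. For the term with $h_{xx}$ it is due to the extra factor of~$x$ in~$\sB$. For $h_{ab}$ it follows from Lemma~\ref{L.Hardy} with $\sigma=\ka+1\geq2$. For $h_{xa}$ we use that $Nu\in L^2$ and
\[
\pd_x\Big(\pd_x-\frac{n-1}x\Big)(x^\ka u_{xa})=x^\ka\Big(\pd_x^2-\frac{\ka(\ka-1)}{x^2}\Big)u_{xa}\,.
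\]
Thus $W$ and $\pd_xW$ are in $x^\ka L^2$. This forces $W=\int_0^x\pd_xW$, and~\eqref{Hardy} gives $v/x\in L^2$ and then $\pd_xv\in L^2$.

At $t=0$ we have $W=0$, so $E$ is the symmetric product of $dt$ and $\pd_tW$. The constraint equations say that $(E_{\mu\nu}-\frac12E^\la_\la\Bg_{\mu\nu})\Bn^\mu t=\frac12\Bg^{tt}\pd_tW_\nu$ vanishes there. Hence $v$ has zero Cauchy data, and $v=0$ by~\eqref{eqW2} and Lemma~\ref{L.energy}.
\end{proof}

\section{Regularity at the conformal boundary}\label{S.regularity}

Here we prove items~(i) and~(ii) of Theorem~\ref{T.smooth}. We work near a compact part of $(-T,T)\times\pd M$ and write $\vt:=x\pd_x$ in the collar coordinates. Variation of constants gives the following fact.

\begin{lemma}\label{L.ODE}
Let $r_-<r_+$, $r_-<\al\leq\be$ and $\be\neq r_+$. If $\phi\in x^\al\cO^l$ and $(\vt-r_-)(\vt-r_+)\phi\in x^\be\cO^l$, then $\phi-c(y)x^{r_+}\in x^\be\cO^l$ for some $c\in C^l$. One can take $c=0$ unless $\al\leq r_+<\be$.
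\end{lemma}

Let $s_0:=\lfloor\frac n2\rfloor+2$. Applying~\eqref{q1} to the $Z$-derivatives of~$u$, we get
\begin{equation}\label{h2}
h\in x^2\cO^{s-s_0}\,,\qquad h_{xx}\in x^3\cO^{s-s_0}\,.
\end{equation}
In particular, under the hypotheses of Theorem~\ref{T.smooth} the metric~$g$ is regular, and it is itself a reference metric of every order.

\begin{proposition}\label{P.expansion}
In Theorem~\ref{T.main}, assume that $E(\ga)\in x^{n-3/2}\cO^{s-1}$ and $s\geq q+3n$. Then there are tensors $c_0,c_1$ of class $C^q$ such that
\[
h-x^{n-1}c_0(y)-x^nc_1(y)\in x^{n+1/2}\cO^q\,.
\]
If the assumptions hold for all~$s$ and $\Bga$ is smooth (respectively, polyhomogeneous), then so is~$h$.
\end{proposition}

\begin{proof}
Multiplying~\eqref{comps} by $x^2$, we obtain
\begin{equation}\label{ODEh}
\begin{gathered}
\vt(\vt-n)h_{ab}=\cR_{ab}\,,\qquad(\vt-2)(\vt-n)h_{xx}=\cR_{xx}\,,\\
(\vt-1)(\vt-n+1)h_{xa}=x\pd_ah_{xx}+\cR_{xa}\,,
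\end{gathered}
\end{equation}
where $\cR=2x^2E(\ga)+x^2A\,Z^{\leq2}h+A'(Z^{\leq2}h,Z^{\leq2}h)$. By~\eqref{h2}, each component decays faster than the smaller indicial root of its equation. Moreover, for $l\leq s-s_0$ and $\al\leq n-\frac32$, the condition $h\in x^\al\cO^l$ implies $\cR\in x^{\al+2}\cO^{l-2}$.

Starting from $\al=\frac32$, we use Lemma~\ref{L.ODE} to raise $\al$ by one, $n-3$ times, until $\al=n-\frac32$. One more application expands $h_{ab}$ and $h_{xx}$ as $c\,x^n$ modulo $x^{n+1/2}$. A last one expands $h_{xa}$ as $c\,x^{n-1}$ modulo $x^{n+1/2}$. In total we have used at most $s_0+2(n-1)\leq3n$ derivatives.

For the last claim, suppose that $h=H+\cO(x^\al)$, where $H$ is a finite expansion and $\al\geq n+\frac12$ is a half-integer. By~\eqref{ODEh}, the indicial operators map $h-H$ to a finite expansion plus $\cO(x^{\al+1})$. The exponents in this expansion are necessarily larger than~$\al$, so they are not indicial roots. Such terms can be solved for without raising the powers of $\log x$, and Lemma~\ref{L.ODE} improves the remainder to $\cO(x^{\al+1})$. By induction $h$ has a full expansion, with no logarithms if $\Bga$ has none.
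\end{proof}

Item~(i) is a special case of the next result. The normal form that it uses is that of Graham and Lee~\cite{GL}; compare also~\cite{CDLS,Shao}.

\begin{proposition}\label{P.FG}
Let $g$ be a regular Einstein metric whose boundary metric is conformal to a smooth Lorentzian metric~$\hg$. Then item~(i) of Theorem~\ref{T.smooth} holds for~$g$, with $X/x>0$ and $Y=y$ on the boundary. Furthermore, $g_X$ is determined by~$\hg$ modulo $\cO(X^n)$.
\end{proposition}

\begin{proof}
By~\eqref{conf}, $|dx|_{\Bg}=1$ on the boundary. For $X=xe^\om$, the equation $|d\log X|_g^2=1$ reads
\[
2\langle dx,d\om\rangle_{\Bg}+x|d\om|_{\Bg}^2=(1-|dx|^2_{\Bg})/x\,.
\]
We prescribe $\om|_{x=0}$ so that $X^2g$ induces~$\hg$. For small~$x$ this is a Hamilton--Jacobi equation $\pd_x\om=H(x,y,\pd_y\om)$, where $H$ is a smooth function of its last argument with values in~$\cB^1$. The method of characteristics gives a solution with bounded $y$-derivatives of all orders. The equation then shows successively that $\om$ is in $\cO^\infty$, $\cB^1$ and $\cB^2$, so $X\in\cB^3$. We define $Y$ by $\langle dX,dY\rangle_{\Bg}=0$. This transport equation has coefficients in~$\cB^2$, so $Y\in\cB^3$. In these coordinates $g=X^{-2}(dX^2+g_X)$ with $g_X=\hg+\cO(X)$.

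Let now $\vt:=X\pd_X$. The tangential Einstein equations and the Gauss equation of the level sets of~$X$ are
\begin{align*}
\vt(\vt-n)g_X&=(\tr\vt g_X)\,g_X+2X^2\Ric(g_X)+\mathcal Q\,,\\
(n-1)\tr\vt g_X&=-X^2R(g_X)+\mathcal Q\,.
\end{align*}
Here $R$ is the scalar curvature and $\mathcal Q$ stands for quadratic forms in $\vt g_X$ with coefficients depending smoothly on~$g_X$. Hence
\begin{equation}\label{FGeq}
\vt(\vt-n)g_X=X^2\Big(2\Ric(g_X)-\frac{R(g_X)}{n-1}g_X\Big)+\mathcal Q\,.
\end{equation}
Since $\vt g_X=\cO(X)$, an expansion of $g_X$ modulo $\cO(X^\al)$ gives one of the right-hand side modulo $\cO(X^{\al+1})$. By Lemma~\ref{L.ODE} and induction over half-integers~$\al$, $g_X$ has a full expansion in terms $X^i(\log X)^j$.

The terms of order~$i$ in the right-hand side of~\eqref{FGeq} only involve terms of $g_X$ of lower order. So for $i<n$ there are no logarithms and the coefficients are determined by~$\hg$, the odd ones being zero. At order~$n$ the only possible logarithmic term is $X^n\log X$, and its coefficient is determined by~$\hg$. This coefficient vanishes by parity if $n$ is odd. If $n$ is even, it is a nonzero multiple of the obstruction tensor~\cite[Chapters~3 and~4]{FG}.

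For $i>n$, inverting $\vt(\vt-n)$ does not raise the power of the logarithm. Thus only terms with $nj\leq i$ occur, and only terms with $j=0$ if $X^n\log X$ is absent. Borel's lemma completes the proof.
\end{proof}

\section{Geometric uniqueness}\label{S.unique}

It remains to prove item~(iii) of Theorem~\ref{T.smooth}. We first match the two metrics at the boundary and at $t=0$ simultaneously.

\begin{lemma}\label{L.match}
After pulling back $g'$ by a diffeomorphism of class~$\cB^3$ that is the identity on $\{t=0\}$ and on $\{x=0\}$, the difference $\Bg'-\Bg$ is $\cO(x^n)$ and vanishes to infinite order at $t=0$.
\end{lemma}

\begin{proof}
By Proposition~\ref{P.FG}, near $\{0\}\times\pd M$ there is a diffeomorphism $\Psi\in\cB^3$, equal to the identity on the boundary, such that $g'':=\Psi^*g'$ satisfies $\Bg''-\Bg=\cO(x^n)$. By local uniqueness for the Cauchy problem~\cite{CBG}, there is a map $\Phi_0$ with $\Phi_0^*g'=g$ that is the identity on $\{t=0\}$. It is defined on a neighborhood of $\{0\}\times M$, which may shrink at infinity. Let $\Phi:=\Psi^{-1}\circ\Phi_0$. We claim that, in the coordinates $z=(t,x,\theta)$,
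\begin{equation}\label{jets}
\pd_t^j(\Phi-\id)|_{t=0}=\cO(x^{n+1})\qquad\text{for all }j\,.
\end{equation}

Write $x\circ\Phi=xe^\om$, so that $\Phi^*\Bg''=e^{2\om}\Bg$. Let $\Gamma,\Gamma''$ and $S,S''$ be the Christoffel symbols and Schouten tensors of $\Bg,\Bg''$, and put $\om_\mu:=\pd_\mu\om$. The conformal transformation laws are
\begin{align}
\pd_\mu\pd_\nu\Phi^\la+\Gamma''^\la_{\al\be}(\Phi)\,\pd_\mu\Phi^\al\pd_\nu\Phi^\be&=\big(\Gamma^\rho_{\mu\nu}+2\delta^\rho_{(\mu}\om_{\nu)}-\Bg_{\mu\nu}\om^\rho\big)\pd_\rho\Phi^\la\,,\label{c1}\\
\Bn_\mu\om_\nu&=(S-\Phi^*S'')_{\mu\nu}+\om_\mu\om_\nu-\tfrac12|d\om|^2_{\Bg}\,\Bg_{\mu\nu}\,.\notag
\end{align}
Let $J$ consist of $\om$, $\pd\om$, $\pd(\Phi-\id)$ and the $(t,\theta)$ components of $\Phi-\id$. The above equations form a closed system
\begin{equation}\label{eqJ}
\pd_\mu J=\cF_\mu(z,J)\,,\qquad\cF_\mu(z,0)=\cO(x^{n-2})\,,
\end{equation}
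where $\cF_\mu$ is a smooth function of~$J$ with values in~$\cO^\infty$. Set $J_j:=\pd_t^jJ|_{t=0}$.

Let us show that $J_0=\cO(x)$. On $\{t=0\}$, $d\Phi_0$ fixes the tangent vectors and maps the unit normal of~$\Bg$ to that of~$\Bg'$. The conformal factor of~$\Phi_0$ equals~$1$ there, and its normal derivative is determined algebraically by the difference of the second fundamental forms of $\Bg$ and~$\Bg'$. Since $\Psi\in\cB^3$, it follows that $J_0\in\cB^1$. We now compute its boundary value. On $\pd M$ we have $\Phi=\id$ and $\Bg''=\Bg$, so $\om=0$ and $d\Phi$ is a linear isometry. It fixes $T\pd M$, $dx$ and the time orientation of the boundary, so it is the identity. Taking $\mu,\nu$ tangent to $\pd M$ in~\eqref{c1} then gives $\Bg_{\mu\nu}\om^\rho=0$ on~$\pd M$. Thus $J_0$ vanishes on~$\pd M$, as we wanted.

As $n\geq3$, the $t$-component of~\eqref{eqJ} gives $J_j=\cO(x)$ for all~$j$, by induction. If all the $J_j$ are $\cO(x^i)$ with $i\leq n-2$, the $x$-component gives $\pd_xJ_j=\cO(x^i)$, so $J_j=\cO(x^{i+1})$. Hence $J_j=\cO(x^{n-1})$. Since $\Gamma''-\Gamma=\cO(x^{n-1})$, Equation~\eqref{c1} yields $\pd_x^2\pd_t^j\Phi|_{t=0}=\cO(x^{n-1})$. Integrating twice in~$x$ proves~\eqref{jets}.

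By Borel's lemma, on a full neighborhood of $\{0\}\times\pd M$ there is a map $\widetilde\Phi=\id+\cO(x^{n+1})$ with the same Taylor series as~$\Phi$ at $t=0$. The maps $\Psi\circ\widetilde\Phi$ and $\Phi_0$ then agree to infinite order at $t=0$. Patching them with a cutoff in~$x$ gives the desired diffeomorphism for small~$|t|$.
\end{proof}

\begin{proof}[Proof of item~(iii) of Theorem~\ref{T.smooth}]
Normalize $g'$ as in Lemma~\ref{L.match} and take $\ga:=g$ as the reference metric. We look for $\Phi$ such that $g_1:=\Phi_*g'$ satisfies $W=0$. The tension field of the identity map from $g_1$ to~$\Bga$ is
\[
\tau^\la=-x^2C^\la-(n-1)x\,\Bg_1^{\la\mu}x_\mu\,,
\]
so $x^2W^\la=-\tau^\la+x(f-n+1)x^\la$. In the collar, write $\Phi=(r,\Phi^a)$ and $p:=|d\log r|^2_{g'}$. The condition $W=0$ becomes
\begin{equation}\label{map}
\begin{aligned}
\square_{g'}\log r+n&=-r^{-1}\Gamma^x_{\mu\nu}\langle d\Phi^\mu,d\Phi^\nu\rangle_{g'}+(\Bga^{xx}-1)(p-\Bga^{xx}-n)\,,\\
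\square_{g'}\Phi^a&=-\Gamma^a_{\mu\nu}\langle d\Phi^\mu,d\Phi^\nu\rangle_{g'}+r\,\Bga^{xa}(p-\Bga^{xx}-n+1)\,,
\end{aligned}
\end{equation}
where $\Bga$ and its Christoffel symbols are evaluated at~$\Phi$.

Parametrize $\Phi(z)=\exp_z\xi(z)$ using a Riemannian metric that, near the boundary, is the product of $(d\log x)^2$ and a metric in~$y$. The components of~$\xi$ are taken in the frame $(x\pd_x,\pd_a)$, so that $r=xe^{\xi^0}$. Recall that $\Gamma^x_{\mu\nu}=\cO(x)$ and $\Bga^{x\mu}-\delta^\mu_x=\cO(x^2)$. After division by~$x^2$, the system~\eqref{map} therefore reads
\[
\Bg'^{\al\be}\pd_\al\pd_\be\xi-\frac{n-1}x\pd_x\xi=F_0+A\,\xi+A'\pd\xi+A''(\pd\xi,\pd\xi)\,,
\]
with coefficients that are admissible functions of $(z,\xi)$. The source $F_0$ has components $W^x/x$ and $W^a$, computed for~$g'$. It is thus $\cO(x^{n-2})$ and vanishes to infinite order at $t=0$.

By~\eqref{conj}, $v:=x^{-\ka}\xi$ must solve a system of the form~\eqref{S}, with $\sm=\ka(\ka+1)$ and $F=\cO(x^{\ka-1})$. With zero Cauchy data, all the formal time derivatives vanish. Theorem~\ref{T.system} gives, for small~$|t|$, a solution $v\in\bigcap_s\cX^s$ that vanishes to infinite order at $t=0$. By Lemma~\ref{L.mult}, $v=\cO(x^{1/2})$ and $Nv=\cO(x^{-1/2})$. The indicial roots of $x^2N$ are $-\ka$ and $\ka+1\geq2$, so Lemma~\ref{L.ODE} gives $v=\cO(x^{3/2})$. The equation now shows that $Nv=\cO(1)$, whence
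\[
\xi=\cO(x^{\ka+2-\ep})\qquad\text{for all }\ep>0\,.
\]

For small $|t|$, the map $\Phi$ is then a diffeomorphism of class $C^2$ up to the boundary. It satisfies $r-x=\cO(x^{\ka+3-\ep})$ and $\Phi^a-y^a=\cO(x^{\ka+2-\ep})$, and so does its inverse. Using that $\Bg'_{xa}=\cO(x^2)$ and $n\geq\ka+2$, we find that $h:=\Bg_1-\Bg$ satisfies
\[
h=\cO(x^{\ka+1-\ep})\,,\qquad h_{xx}=\cO(x^{\ka+2-\ep})\,.
\]
That is, $u:=\sB^{-1}h=\cO(x^{1-\ep})$. Since $g_1$ is Einstein and $W=0$, $u$ solves~\eqref{S} with $F=0$, which gives $Nu=\cO(x^{-2\ep})$. Taking $\ep<\frac14$, we conclude that $u\in\cX^s$. As its Cauchy data vanish, $u=0$ by Theorem~\ref{T.system}. Hence $\Phi_*g'=g$.
\end{proof}

\appendix

\section{Reference metrics and compatibility conditions}\label{A.compat}

\noindent{\em Existence of reference metrics.} Let $\hg\in C^{s+n+1}$ be Lorentzian near $I\times\pd M$, with $dt$ and $\pd_t$ timelike. By~\cite[Chapters~3 and~4]{FG}, there are tensors $g_{(2j)}$, given by universal expressions in the derivatives of~$\hg$ of order at most~$2j$, such that the metric defined by
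\[
\Bga=dx^2+\hg+\sum_{1\leq j\leq n/2}x^{2j}g_{(2j)}
\]
has $E_{ab}(\ga)=O(x^{n-2})$ and $E_{xa}(\ga),E_{xx}(\ga)=O(x^{n-1})$. The tensor $x^2E(\ga)$ is a smooth function of~$x$ and of $n+2$ derivatives of~$\hg$. Therefore
\[
\sB^{-1}E(\ga)\in x^{(n-3)/2}\cO^{s-1}\subset\cH^{s-1}\,.
\]
The conditions $\Bga_{tt}<0$ and $(\Bga_{ij})>0$ are convex, so a partition of unity extends $\ga$ to a reference metric of order~$s$.

For odd~$n$ one also has $E_{ab}(\ga)=O(x^{n-1})$. The hypothesis on $E(\ga)$ in Proposition~\ref{P.expansion} is then satisfied, with $\Bga$ smooth if $\hg$ is. For even~$n$ it is satisfied after adding the term $x^n\log x$ determined by the obstruction tensor.\smallskip

\noindent{\em A geometric criterion.} As in~\cite[Appendix~A]{EK}, compatibility holds when the initial data agree to high enough order with a formal solution at the corner. Let $\ga$ be any reference metric of order~$s$, let $(\tg_\ga,K_\ga)$ be the data that it induces, and let $p>s+\frac n2$. Suppose that
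\[
x^2(\tg-\tg_\ga)\in x^p\cO^s\,,\qquad x^2(K-K_\ga)\in x^p\cO^{s-1}\,,
\]
and that $\pd_t^jE(\ga)|_{t=0}\in x^{p-2-j}\cO^{s-2-j}$ for $j\leq s-2$. Near $\pd M$, use the lapse and shift of~$\ga$. Then $\pd_t^jh|_{t=0}\in x^{p-j}\cO^{s-j}$ for $j=0,1$ by~\eqref{Wlin}, and for $j\leq s$ by induction using~\eqref{comps}. Since $p-j-\ka-1>s-j-\frac12$, this implies~\eqref{compat}. These assumptions are only needed near~$\pd M$; elsewhere it is enough that $(\tg,K)\in H^s\times H^{s-1}$.\smallskip

\noindent{\em Necessity in the smooth case.} Suppose that the data $(\tg,K,\hg)$, with $\hg$ smooth and as above, admit some regular Einstein development~$g$. Replace the coordinates $(X,Y)$ of Proposition~\ref{P.FG} by smooth ones $(x',y')$ that differ from them by $\cO(x^3)$. Then $x'^2g=dx'^2+\hg+\cO(x^2)$. For small $|t|$, a smooth diffeomorphism that preserves~$t$ and fixes the boundary and the initial surface makes $x'$ independent of time and $\pd_t$ timelike. Now $g$ is a reference metric of every order, for which all the $u_j$ vanish. Hence, up to the choice of coordinates and of~$\ga$, the hypotheses of Theorem~\ref{T.smooth} are necessary as well as sufficient for the existence of a regular solution.

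\begin{thebibliography}{99}

\bibitem{CV} D.A. Carranza and J.A. Valiente Kroon, Construction of anti-de Sitter-like spacetimes using the metric conformal Einstein field equations: the vacuum case, arXiv:1807.04212.

\bibitem{CBG} Y. Choquet-Bruhat and R. Geroch, Global aspects of the Cauchy problem in general relativity, Comm. Math. Phys. 14 (1969) 329--335.

\bibitem{CDLS} P.T. Chru\'sciel, E. Delay, J.M. Lee and D.N. Skinner, Boundary regularity of conformally compact Einstein metrics, J. Differential Geom. 69 (2005) 111--136.

\bibitem{DH} C.M. Dafermos and W.J. Hrusa, Energy methods for quasilinear hyperbolic initial-boundary value problems. Applications to elastodynamics, Arch. Rational Mech. Anal. 87 (1985) 267--292.

\bibitem{EK} A. Enciso and N. Kamran, Lorentzian Einstein metrics with prescribed conformal infinity, J. Differential Geom. 112 (2019) 505--554; arXiv:1412.4376.

\bibitem{FGQ} C. Fefferman and C.R. Graham, $Q$-curvature and Poincar\'e metrics, Math. Res. Lett. 9 (2002) 139--151.

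\bibitem{FG} C. Fefferman and C.R. Graham, {\em The ambient metric}, Princeton University Press, Princeton, 2012.

\bibitem{Friedrich} H. Friedrich, Einstein equations and conformal structure: existence of anti-de Sitter-type space-times, J. Geom. Phys. 17 (1995) 125--184.

\bibitem{GL} C.R. Graham and J.M. Lee, Einstein metrics with prescribed conformal infinity on the ball, Adv. Math. 87 (1991) 186--225.

\bibitem{Holzegel} G. Holzegel, Well-posedness for the massive wave equation on asymptotically anti-de Sitter spacetimes, J. Hyperbolic Differ. Equ. 9 (2012) 239--261.

\bibitem{HW} G.T. Horowitz and D. Wang, Gravitational corner conditions in holography, arXiv:1909.11703.

\bibitem{HKM} T.J.R. Hughes, T. Kato and J.E. Marsden, Well-posed quasi-linear second-order hyperbolic systems with applications to nonlinear elastodynamics and general relativity, Arch. Rational Mech. Anal. 63 (1977) 273--294.

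\bibitem{Kato} T. Kato, {\em Abstract differential equations and nonlinear mixed problems}, Lezioni Fermiane, Scuola Normale Superiore, Pisa, 1985.

\bibitem{Metsaev} R.R. Metsaev, CFT adapted gauge invariant formulation of arbitrary spin fields in AdS and modified de Donder gauge, Phys. Lett. B 671 (2009) 128--134; arXiv:0808.3945.

\bibitem{Nutzi} A. N\"utzi, Linear perturbations of Anti-de Sitter with dissipative boundary conditions, arXiv:2612.09801.

\bibitem{Shao} A. Shao, The near-boundary geometry of Einstein-vacuum asymptotically anti-de Sitter spacetimes, arXiv:2008.07396.

\bibitem{Souetre} L. Sou\^etre, Geometric reflective boundary conditions for asymptotically Anti-de Sitter spaces, arXiv:2507.20661.

\bibitem{Vasy} A. Vasy, The wave equation on asymptotically anti de Sitter spaces, Anal. PDE 5 (2012) 81--144.

\bibitem{Warnick} C.M. Warnick, The massive wave equation in asymptotically AdS spacetimes, Comm. Math. Phys. 321 (2013) 85--111.

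\end{thebibliography}

\end{document}
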